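\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem*{thm}{\sc Theorem}
\newtheorem{lem}{\sc Lemma}
\newtheorem{prop}[lem]{\sc Proposition}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\fo}{\mathfrak o}\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}\newcommand{\cI}{\mathcal I}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\res}{\mathrm{res}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\RG}{\mathrm R\Gamma}
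\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title{Tame derivatives of pseudomeasures\\ and Lichtenbaum's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
Throughout, $F$ denotes a totally real number field of degree $d$, with ring of integers $\fo$ and discriminant $D_F$, and $n\ge3$ is an odd integer. The function $\zeta_F(s)$ has a zero of order $d$ at $s=1-n$; let $\zeta_F^*(1-n)$ be its leading coefficient. In terms of motivic cohomology put
$$h_n=|H^2(\fo,\Z(n))|\,,\qquad w_n=|H^1(\fo,\Z(n))_{\rm tors}|\,.$$
Let $\Reg_n$ be the covolume of the image of $H^1(\fo,\Z(n))$ in $((2\pi i)^{n-1}\R)^d$ under Beilinson's regulator, where $((2\pi i)^{n-1}\Z)^d$ has covolume $1$.

\begin{thm}
For every totally real $F$ and every odd $n\ge3$,
$$\zeta_F^*(1-n)=\pm\,\frac{h_n\,\Reg_n}{w_n}\ .$$
\end{thm}

Up to powers of $2$, $h_n$ and $w_n$ are the orders of $K_{2n-2}(\fo)$ and $K_{2n-1}(\fo)_{\rm tors}$, and in that form this is Lichtenbaum's conjecture [Li]. Borel [Bo] showed that the quotient of the two sides is rational. Equality is known for abelian $F/\Q$ (see [BG, HK1, Fl] and [FM, \S5.8.3]). Those proofs depend on cyclotomic elements, which have no known substitute over a general $F$. For even $n$ no regulator occurs, and the corresponding formula is due to Wiles [Wi1] at odd primes; for the prime $2$ see [Ch]. So the theorem completes the proof of Lichtenbaum's conjecture for totally real fields.

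Ritter and Weiss [RW] obtain congruences for the pseudomeasure of Deligne and Ribet [DR] by treating it as a constant term. We treat it as the boundary value of an Eisenstein class for $\GL_n$ over $F$. Stokes' theorem then relates the $p$-adic zeta value at $s=n$ to the $p$-adic regulator of the cycle that underlies Borel's theorem. The models for this are Siegel's inductive computation of volumes and Colmez's residue formula [Co].

The relation is empty if the $p$-adic zeta value is zero. Schneider's conjecture [Sc] would exclude this, but it is open. We therefore differentiate the pseudomeasure in the direction of tamely ramified characters, and construct matching derivatives of the cycle from Hecke operators. The use of auxiliary primes goes back to Kolyvagin, to Wiles [Wi2] and to Taylor--Wiles. For $\GL_1$ our derivatives are those of Dasgupta and Spie{\ss} [DS]. Besides the abelian case and the comparison of $K$-theory with motivic and \'etale cohomology [We, VI], the deep results that we quote are those of Dasgupta--Kakde--Silliman [DKS], Huber--Kings [HK2] and Flach--Krause--Morin [FKM]. Each is stated where it is used.

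The paper is arranged as follows. In \S1 we choose the auxiliary primes and find the leading tame derivative of the pseudomeasure. The Eisenstein class is constructed in \S2. The cycles are constructed in \S3, which also contains the boundary formula. Their regulators are computed in \S4, and \S5 puts these results together. The last section comments on fields with complex places.

\section{\sc Auxiliary primes}

Let $A(F)=|\zeta_F^*(1-n)|\,w_n/h_n\Reg_n\in\Q^\times$ and fix a prime $p$, possibly $2$. A \emph{constant} is a non-zero number that depends only on $n,d,p$. We write $a\sim b$ if $a$ is $b$ times a constant times a $p$-adic unit. We shall prove
\begin{equation}\label{goal}
A(F)\sim1\qquad\text{whenever }d>n\,.
\end{equation}
This implies the theorem. There are real abelian fields of every degree and they have $A=1$, so (\ref{goal}) makes $A(F)$ a $p$-adic unit when $d>n$. For arbitrary $F$ take a prime $l>n$, $l\ne p$, and a totally real extension $F'/F$ with group $(\Z/l)^2$ and intermediate fields $F_0,\dots,F_l$. Decomposing under this group of order prime to $p$ shows that $A(F')A(F)^l/\prod A(F_i)$ is a $p$-adic unit. Hence so is $A(F)$, for every $p$.

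From now on $d>n$. Put $F_p=F\otimes\Q_p$ and $\fo_p=\fo\otimes\Z_p$. The letter $\cN$ stands for norms and for the cyclotomic character. Fix a prime $\fl=(\ell)$ of $F$, with $\ell$ totally positive, above a rational prime $\ne p$ that splits completely in $F$. The conjugates $\sigma(\ell)$ are then multiplicatively independent.

Let $C=\RG_c(\fo[1/p],\Z_p(n))$ be the mapping fibre of localization at the places above $p\infty$. It can be represented by free modules in degrees $1,2,3$. Its Euler characteristic is $0$, since $n$ is odd, and $H^3(C)$ is finite cyclic. Thus
\begin{equation}\label{C}
C\simeq\Z_p^\delta[-1]\oplus\Z_p^\delta[-2]\oplus(\Z_p^b\xrightarrow{B}\Z_p^b)\oplus(\Z_p\xrightarrow{u}\Z_p)\,,\qquad\tau:=\det(B)/u\in\Q_p^\times\,,
\end{equation}
with the last two summands in degrees $1,2$ and $2,3$. (Schneider's conjecture says $\delta=0$.) The first summand gives classes $y_1,\dots,y_\delta\in H^1(\fo[1/p],\Z_p(n))$. By Poitou--Tate duality, the projection to the second gives $\alpha_1,\dots,\alpha_\delta\in H^1(\fo[1/p],\Z_p(1-n))$. As $h_n$ is finite, the sequence
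$$0\to H^1(C)\otimes\Q\to H^1(\fo[1/p],\Q_p(n))\to H^1(F_p,\Q_p(n))\to H^2(C)\otimes\Q\to0$$
is exact. So we can complete our classes to bases $y_1,\dots,y_d$ of $H^1(\fo[1/p],\Q_p(n))$ and $\alpha_1,\dots,\alpha_d$ of $H^1(F_p,\Q_p(1-n))$ such that the local pairing $\pair{\alpha_i,y_j}$ is $1$ for $i=j>\delta$ and $0$ otherwise.

Let $\mathbf y\in\bigwedge^dH^1(\fo[1/p],\Q_p(n))$ be $|H^2|/|H^1_{\rm tors}|$ times the wedge of a basis of $H^1/{\rm tors}$, where $H^i=H^i(\fo[1/p],\Z_p(n))=H^i(\fo,\Z(n))\otimes\Z_p$. Define $\mathbf y_p$ in the same way from $H^i(F_p,\Z_p(n))$. In the cohomology sequence of $C$ the real places contribute a constant, so
\begin{equation}\label{y}
\mathbf y\sim\tau\mu\cdot y_1\wedge\dots\wedge y_d\,,\qquad\text{where }\mu=\pair{\alpha_1\wedge\dots\wedge\alpha_d,\mathbf y_p}\,.
\end{equation}

Set $R=\Z/p^r$, with $r$ large. At a prime that splits in $F(\mu_{p^r})$ we trivialize the Tate twists of $R$ by choosing a root of unity.

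\begin{lem}\label{primes}
There is an integer $c$ such that, for every $r$, one can find a set $Q=\{\fq_1,\dots,\fq_\delta\}$ of primes not dividing $p\fl$ and split in $F(\mu_{p^r})$, and characters $\psi_\fq:G_F\to R$ for $\fq\in Q$, with the following properties.
\begin{enumerate}
\item The determinants of $(y_i(\Fr_{\fq_j}))_{i,j\le\delta}$ and $(\alpha_i(\Fr_{\fq_j}))_{i,j\le\delta}$ lie in $p^cR^\times$.
\item $\psi_\fq$ is unramified outside $\fq$ and trivial at the places above $p\fl\infty$. On the units at $\fq$ it induces a surjection $x_\fq:(\fo/\fq)^\times\to R$ with $x_\fq(-1)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be a finite set of primes that contains the divisors of $p\fl$ and generates the class group, and let $U$ be the group of $\Sigma$-units. The $y_i$ and $\alpha_i$ with $i\le\delta$, together with the Kummer classes of a basis of $U/\pm1$, define an equivariant homomorphism
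$$G_{F(\mu_{p^\infty})}\to\Z_p(n)^\delta\times\Z_p(1-n)^\delta\times\Z_p(1)^{{\rm rk}\,U}\,.$$
Restriction to this group is injective on $H^1(F,\Q_p(j))$ for $j\neq0$, and the three twists are distinct. So the image is open. Choose $g_j$ with image $(p^{c'}e_j,p^{c'}e_j,0)$ and put $c=c'\delta$. Choose distinct $\fq_j\notin\Sigma$ with Frobenius close to $g_j$. Then 1.\ holds, and $U$ consists of $p^r$-th powers modulo each $\fq\in Q$.

The id\`ele group is generated by $F^\times$, the local units, and the $F_v^\times$ with $v\in\Sigma$ or $v|\infty$. Hence any surjection $(\fo/\fq)^\times\to R$ extends to an id\`ele class character as in 2.
\end{proof}

\noindent{\sc Convention.} The groups below depend on $r$, through $R$ and $Q$. We neglect torsion that is bounded independently of $r$. Formally, we apply the exact functor $(Y_r)_r\mapsto\Q\otimes\prod_rY_r$ before asserting that a group vanishes, that a map is injective or surjective, or that two classes agree. Numbers then lie in the $\Q_p$-algebra $\Q\otimes\prod_r\Z/p^r$, and the word ``unit'', also in the definition of $\sim$, refers to $\prod_r\Z/p^r$. An element of $\Q_p$ that is a unit in this sense lies in $\Z_p^\times$.

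\medskip
Put $\Omega=R[X_\fq:\fq\in Q]/(X_\fq^2:\fq\in Q)$, with augmentation ideal $\cI$, and $\Psi=\prod_\fq(1+\psi_\fq X_\fq):G_F\to\Omega^\times$. Let $S$ consist of $Q$ and the places above $p\infty$. Let $G$ be the Galois group of the CM extension of $F$ cut out by $\mu_{p^r}$ and the $\psi_\fq$, and let $\theta_S=\sum_{g\in G}\zeta_S(0,g)g^{-1}$. By [DR], $(1-\cN\fl\,\Fr_\fl^{-1})\theta_S$ lies in $\Z_p[G]$. Denote by $\Theta\in\Omega$ its image under $g^{-1}\mapsto\Psi\cN^{-n}(g)$. This is the smoothed pseudomeasure at $s=n$, together with its tame derivatives.

\begin{prop}\label{leading}
Up to a unit, $\Theta=(1-\cN\fl^{1-n})\,\tau\,p^{2c}\prod_{\fq\in Q}X_\fq$.
\end{prop}

\begin{proof}
We use the minus part of the equivariant Tamagawa number conjecture at $s=0$, proved for all $p$ in [DKS, Theorem 1 and \S1.1]. Let $\Z_p[G]_-$ be the quotient of $\Z_p[G]$ in which complex conjugation is $-1$, and represent $\RG_c(\fo_S,\Z_p[G]_-)$ by free modules of ranks $a,a+1,1$ in degrees $1,2,3$. The theorem says that the vector of signed maximal minors of the first differential is a unit times $\theta_S$ times the second differential.

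Multiply this identity by $1-\cN\fl\,\Fr_\fl^{-1}$ and change the base to the local ring $\Omega$. It then holds for every representative of this shape of $\RG_c(\fo_S,\Omega(\Psi^{-1})(n))$, and every such representative over $R$ lifts to $\Omega$.

Over $R$ the complex is the mapping fibre of $C\otimes R\to\bigoplus_\fq\RG(\fo/\fq,R(n))=R^\delta\oplus R^\delta[-1]$. So it arises from (\ref{C}) by adding basis vectors $e_\fq$ in degree $1$ and $e'_\fq$ in degree $2$. We have $de_\fq=0$, and $dy_i$ has $e'_\fq$-coordinate $\pm y_i(\Fr_\fq)$. The class of $e_\fq$ comes from a generator of $H^0(F_\fq,R(n))$.

After lifting to $\Omega$ we have $de_\fq\equiv\sum_{\fq'}X_{\fq'}b_{\fq\fq'}\bmod\cI^2$, where $b_{\fq\fq'}$ represents the Bockstein $\pm\psi_{\fq'}\cup e_\fq$. Its $i$-th coordinate in the second summand of (\ref{C}) is, up to sign, the local pairing of $\psi_{\fq'}$ and $\alpha_i$ at $\fq$. This is $0$ for $\fq'\ne\fq$, and it is $\alpha_i(\Fr_\fq)$ times a unit independent of $i$ for $\fq'=\fq$.

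Now take the minor that omits the last summand of (\ref{C}). The $\delta$ columns $de_\fq$ lie in $\cI$ and $\cI^{\delta+1}=0$, so the other columns matter only modulo $\cI$. The matrix is then block triangular. By Lemma \ref{primes} its determinant is a unit times $\det(B)\,p^{2c}\prod X_\fq$. The corresponding entry of the second differential is $u$ modulo $\cI$.
\end{proof}

\begin{lem}\label{span}
For $\fp|p$, the image of the Chern class $K_{2n-1}(\fo_\fp)\to H^1(F_\fp,\Q_p(n))$ spans the target over $\Q_p$.
\end{lem}

\begin{proof}
Take $r$ so large that the minor just computed is non-zero. Let $F'/F$, with group $\Delta$, be cut out by the $\psi_\fq$. Our complex lifts further to one representing $\RG_c(\fo_S,\Z_p[\Delta](n))$, and the minor is non-zero at some character $\chi$ of $\Delta$. For $\overline\Q_p(\chi)(n)$ we get $H^1_c=0$, hence $H^2_c=0$. So $H^1(\fo_S,\overline\Q_p(\chi)(n))$ maps onto the local cohomology at $\fp$. This group is a summand of $K_{2n-1}(\fo_{F'})\otimes\overline\Q_p$, and $\fp$ splits completely in $F'$.
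\end{proof}

\section{\sc Eisenstein classes}

For $1\le m\le n$ put $V=F^m$, $V_{(p)}=\fo_{(p)}^m$, $V_p=\fo_p^m$, $V_\R=V\otimes\R$ and $G_m=\GL_m(\fo_p)$. Let $\Gamma_m\subset\GL_m(\fo_{(p)})$ be the group of matrices with totally positive determinant. Let $\A$ be the ring of finite ad\`eles of $F$ away from $p$. On $\Gamma_m$ the character $\varepsilon=\cN\circ\det$ equals $|\det|_\A^{-1}$.

All functions are locally constant, compactly supported and $R$-valued. Let $\cC$ be the module of functions on $V_p$, twisted by $\varepsilon^{-1}$, and let $\cC^\circ$ consist of those supported on the unimodular vectors. Let $\cD=\bigotimes'_{v\nmid p}\cD_v$ be the module of functions on $\A^m$, twisted by $|\det|_\A^{-1}$. The Haar integral $\int:\cD\to R$ is invariant; its kernel is $\cD^0$, and $\cD_v^0$ is defined likewise. The twists cancel in $\cC\otimes\cD$.

For a $\Gamma_m\ltimes V_{(p)}$-module $Y$, the complex $B(Y)=(Y\otimes C_*(V_\R))_{V_{(p)}}$, formed with singular chains, computes $H_*(V_{(p)},Y)$. A lattice in $V_{(p)}$ acts on each element of $\cC\otimes\cD$ through a finite group, and its homology sees only the coinvariants of the prime-to-$p$ part. In the limit these are the coinvariants of $\A^m$. Hence $B(\cC\otimes\cD^0)$ is acyclic and $B(\cC\otimes\cD)\simeq B(\cC)$. The homology of $B(\cC)$ is the direct limit, under transfer, of the $H_*(p^jV_{(p)},R(\varepsilon^{-1}))$. Only the top degree survives, so $\varphi\mapsto\varphi\otimes[0]$ defines
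$$h:\cC\to B(\cC)\simeq R[md]$$
in the derived category of $\Gamma_m$-modules. The homology of $V_{(p)}$ here agrees with the continuous homology of $V_p$. So $h$ is the restriction of a continuous class of $G_m\ltimes V_p$, characterized by its restriction to $V_p$ and compatible with change of $r$.

Next consider the equivariant chain map
\begin{equation}\label{theta}
B(\cC\otimes\cD)\to C_*(V_\R,V_\R\smallsetminus0)\simeq R[md]\,,\qquad\varphi\otimes c\mapsto\sum_{w\in V_{(p)}}\varphi(w)\,(c-w)\,.
\end{equation}
It is a quasi-isomorphism, as one sees by applying it to the characteristic function of $\hat\fo^m$ times the fundamental cycle of $V_\R/\fo^m$. For $Y\subset\cC\otimes\cD$ let $\Phi(Y)$ be the mapping fibre of its restriction to $B(Y)$. Since (\ref{theta}) kills $\varphi\otimes[0]$ when $\varphi(0)=0$, we obtain
$$\Eis:\cC^\circ\otimes\cD^0\to\Phi(\cC\otimes\cD^0)\simeq R[md-1]\,.$$
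This is the Eisenstein class of Nori and Sczech, in the integral form of [BKL]. The definition also works with $\Z_{(p)}$ or $\mathbb C$ in place of $R$.

For $m=n$ let $L=Fe_1$, with stabilizer $P\subset\Gamma_n$. Then $P^+=(\Gamma_1\times\Gamma_{n-1})\ltimes N$ has index $2^d$ in $P$, and $N$ is free of rank $\nu=(n-1)d$ over $\Z_{(p)}$. Let $\cD'_\fl\subset\cD_\fl^0$ consist of the functions with integral zero on every coset of $L_\fl$. Write $\res$ for restriction of functions to $L$, and $e\in H^\nu(\Gamma_{n-1},\Z)$ for the Euler class of $(V/L)_\R$.

\begin{lem}\label{eis}
\begin{enumerate}
\item The connecting map of $0\to\cD^0\to\cD\to R\to0$ takes $\Eis$ to $\pm h|_{\cC^\circ}$.
\item Over $P^+$, on functions whose $\fl$-component is in $\cD_\fl'$, we have $\Eis=\pm\,e\cup(\Eis\circ\res)$.
\item Let $m=1$, and let $\varphi\in\cC^\circ\otimes\cD^0$ be $\Z_{(p)}$-valued and invariant under the group $E$ of totally positive units. With a sign independent of $\varphi$,
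$$\pair{[E]\otimes\varphi,\Eis}=\pm2^{-d}\sum_{w\in F^\times/E}\varphi(w)\,{\rm sgn}(\cN w)\,|\cN w|^{-s}\,\Big|_{s=0}\,.$$
\end{enumerate}
\end{lem}

\begin{proof}
For 1., the sequence tensored with $\cC^\circ$ maps to the exact sequence
$$0\to\Phi(\cC\otimes\cD^0)\to\Phi(\cC\otimes\cD)\to B(\cC)\to0\,,$$
whose middle term is acyclic.

For 2., the functions in question form an acyclic module for $L\cap V_{(p)}$. Repeat the construction for this module, using chains in $L_\R$ and summing over $w\in L\cap V_{(p)}$. The resulting mapping fibre is $C_*(L_\R,L_\R\smallsetminus0)[-1]$, and $\res$ identifies it with the one for $m=1$. It also maps to $\Phi(\cC\otimes\cD^0)$, because the terms of (\ref{theta}) with $w\notin L$ vanish on chains in $L_\R$. The induced map $C_*(L_\R,L_\R\smallsetminus0)\to C_*(V_\R,V_\R\smallsetminus0)$ is the Euler class.

Assertion 3.\ is well known [BKL, BCG]; we recall the argument. On $\R_{>0}^d\times V_\R$ take the form $\omega(t,v)=\bigwedge_\sigma e^{-\pi t_\sigma^2v_\sigma^2}d(t_\sigma v_\sigma)$. As $t\to\infty$ along a ray, $\sum_w\varphi(w)\omega(t,v-w)$ computes (\ref{theta}). As $t\to0$ it decays exponentially, by Poisson summation. Integration along the rays thus gives an equivariant null homotopy of (\ref{theta}) on the acyclic complex $B(\cC\otimes\cD^0)$, and so represents $\Eis$. Now put $v=0$, insert $\cN(t)^s$, and unfold the integral over $\R_{>0}^d/E$.
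\end{proof}

The stabilizer of $e_1$ in $G_n$ is an affine group $G_{n-1}\ltimes N_p$, and $\cC^\circ$ is induced from its character $\varepsilon^{-1}$. Evaluate the class $h$ of this affine group on the constant function $1$. The result lies in $H^\nu(G_{n-1}\ltimes N_p,R(\varepsilon^{-1}))$ and restricts to the orientation class of $N_p$. By Shapiro's lemma it is a class $\beta\in H^\nu(G_n,\cC^\circ)$. By equivariance, the value of $\res\,\beta$ on the fundamental class of $N$ is the function $\pm\cN^{-n}$ on $\fo_p^\times$. In the limit over $r$ we put
$$\gamma=h\cup\beta\in H^{(2n-1)d}_{\rm cont}(G_n,\Z_p)\,.$$

\section{\sc Derived fundamental classes}

For $v\nmid p$ let $\cL_v$ be the free $R$-module on the lattices $\Lambda\subset F_v^m$. Define $\kappa_v:\cL_v\to\cD_v$ by $\Lambda\mapsto1_\Lambda/\vol(\Lambda)$.

Let $\fq\in Q$ have residue field $k$ and uniformizer $\varpi$. Since $|k|=1$ in $R$, all twists and volumes of lattices at $\fq$ are trivial. We define a directed graph $\cG_\fq$. Its vertices are the pairs $(\Lambda,l)$ with $l$ a line in $\Lambda/\varpi\Lambda$. Put $\Lambda'=\Lambda+\varpi^{-1}l$. There is an edge from $(\Lambda,l)$ to $(\Lambda',l')$ for each line $l'$ that maps onto $\Lambda'/\Lambda$. Along this edge, $\varpi^{-1}$ identifies $l$ with $\Lambda'/\Lambda\simeq l'$. Every vertex has $|k|^{m-1}$ incoming and $|k|^{m-1}$ outgoing edges.

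Let $\cV$ be the free $R$-module on the vertices. Let $\tilde\cV$ be generated by $\cV$ and symbols $[\Lambda,v]$, for $0\ne v\in\Lambda/\varpi\Lambda$, subject to
$$[\Lambda,bv]=[\Lambda,v]+x_\fq(b)\,(\Lambda,kv)\qquad(b\in k^\times)\,.$$
There is an exact sequence $0\to\cV\to\tilde\cV\to\cV\to0$, on which summation over outgoing edges defines an operator $T$. Put
$$W_\fq=(\cV\xrightarrow{\,T-1\,}\cV)\qquad\text{in homological degrees }1,0\,.$$
This complex is resolved by the total complex $\cV\to\tilde\cV\oplus\cV\to\tilde\cV$. Define $\dot\kappa_\fq:W_\fq\to\cD_\fq[1]$ by the map $(g,f)$ on the middle term, where
$$f(\Lambda,l)=1_\Lambda\,,\qquad g(\Lambda,l)=1_{\Lambda'}-1_\Lambda\,,\qquad g[\Lambda,v]=-\sum_{b\in k^\times}x_\fq(b)\,1_{b\varpi^{-1}v+\Lambda}\,.$$
The map $g$ respects the relations and equals $f\circ(T-1)$ on $\cV$, so this is a chain map.

Summation over outgoing edges also maps $W_\fq$ to the cellular chain complex of $\cG_\fq$. We have $\int g=0$, because $\sum_bx_\fq(b)=x_\fq(-1)=0$. Hence $\int\dot\kappa_\fq$ comes from the equivariant class in $H^1(\cG_\fq,R)$ that $x_\fq$ attaches to the $k^\times$-torsor $l\smallsetminus0$. We call this class $x_\fq$ too.

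For $I\subset Q$ put
$$W_I=W_I^m=\bigotimes_{\fq\in I}W_\fq\otimes\bigotimes_{v\notin I,\ v\nmid p\fl}\cL_v\,,\qquad\kappa_I=\bigotimes\dot\kappa_\fq\otimes\bigotimes\kappa_v\,,\qquad x_I=\textstyle\int\kappa_I:W_I\to R[|I|]\,.$$

For $m=1$ we need a variant. Let $\cE_v$ be the module of functions on $F_v$ twisted by $|\cdot|_v^{-n}$, and let $\cE_v^0$ consist of those with integral $0$. Then $\varphi\mapsto\cN^{-n}\otimes\varphi$ is a $\Gamma_1$-map $\bigotimes'\cE_v\to\cC^\circ\otimes\cD$. Define $\kappa'_v:\cL_v\to\cE_v$ by $\fa\mapsto1_\fa/\vol(\fa)^n$, and form $\kappa'_I$ from the $\dot\kappa_\fq$ and the $\kappa'_v$. Finally define
$$\kappa^0_\fl:\cL_\fl\to\cE_\fl^0\,,\qquad\fa\mapsto\kappa'_\fl(\fa)-\cN\fl^{1-n}\kappa'_\fl(\fl\fa)\,.$$

As in \S2, a smooth $N(\A)$-module $Y$ satisfies
\begin{equation}\label{nil}
H_u(N,Y)=Y_N\otimes\textstyle\bigwedge^uN\,.
\end{equation}
So $JY=H_\nu(N,Y)$ is an exact functor to $\Gamma_1\times\Gamma_{n-1}$-modules, and it can be computed place by place.

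\begin{lem}\label{jac}
We have $J\cL_v^n=\cL^1_v\boxtimes\cL_v^{n-1}$ and $JW_I^n=\bigoplus_{I'\subset I}W^1_{I'}\boxtimes W^{n-1}_{I\smallsetminus I'}$. On the summand $I'$, the map $J(\res\circ\kappa_I)$ is $\pm\kappa'_{I'}\boxtimes x_{I\smallsetminus I'}$.
\end{lem}

\begin{proof}
The $N$-orbit of a lattice $\Lambda$ is determined by $\fa=\Lambda\cap L_v$ and $\bar\Lambda=\Lambda/\fa$. As basis of $J\cL_v$ we take the fundamental classes of the stabilizers ${\rm Hom}(\bar\Lambda,\fa)$. In (\ref{nil}) these carry the factor $\vol(\bar\Lambda)/\vol(\fa)^{n-1}$, which turns $\res(\kappa_v\Lambda)$ into $\kappa'_v(\fa)$.

At $\fq\in I$ there are two kinds of symbols $[\Lambda,v]$. If $v\in\fa/\varpi\fa$, the orbit is $[\fa,v]\boxtimes\bar\Lambda$. Otherwise it is $\fa\boxtimes[\bar\Lambda,\bar v]$. This decomposes $J\tilde\cV$ and $J\cV$ into two summands, and we check that $T$ respects them.

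On the second kind, $T$ induces $|k|$ times the operator $T$ of rank $n-1$. On the first kind, one outgoing edge gives the operator $T$ of rank $1$. The others give $\varpi^{-1}\fa\boxtimes\sum_{w\ne0}[\bar\Lambda,w]$, which vanishes since $|k^\times|=0=\sum_bx_\fq(b)$ in $R$.

On the first summand, $\res(g,f)$ is the map $(g,f)$ of rank $1$. On the second, $\res\,g=0$ and $\res f=1_\fa$.
\end{proof}

Let $X_m=\GL_m(F\otimes\R)/{\rm O}(m)^d\,\R_{>0}$, of dimension $d_m=dm(m+1)/2-1$, and let $\bar X_m$ be its Borel--Serre bordification [BS]. We write $H_*(Y)$, $H^\partial_*(Y)$ and $H_*^{\rm rel}(Y)$ for the $\Gamma_m$-equivariant homology of $\bar X_m$, $\partial\bar X_m$ and the pair, with coefficients in $Y$. The congruence subgroup of level $p^2$ is torsion free and has fixed index. By our convention we may therefore argue as if $\Gamma_m$ were torsion free, taking fundamental classes and volumes in the orbifold sense.

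Each term of $W_I\otimes\cL_\fl$ is free on a $\Gamma_m$-set with finitely many orbits and arithmetic stabilizers. Its homology $H^{\rm rel}_j$ vanishes for $j>d_m$, and for $j=d_m$ it consists of the invariant functions on that set. The function $1$ is fixed by each $T$. On the top term it therefore defines a \emph{derived fundamental class}
$$[X_m]_I\in H^{\rm rel}_{d_m+|I|}(W_I\otimes\cL_\fl)\,.$$

Forgetting the lattice at $\fl$ makes this cycle compact. For $I=\emptyset$ the phenomenon is familiar from the cohomology of $S$-arithmetic groups; compare [BY].

\begin{lem}\label{bdry}
Let $2\le m\le n$ and $j\ge d_m+|I|-1$.
\begin{enumerate}
\item $H_j^\partial(W_I)=0$. The same holds for each term of $W_I$, placed in its degree.
\item For $m=n$ the map $H_j(P,W_I\otimes\cD'_\fl)\to H_j^\partial(W_I\otimes\cD_\fl)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
The boundary is equivariantly homotopy equivalent to the Tits building. So $H^\partial_*(Y)$ is computed by spectral sequences from the groups $H_i(M,H_u(N',Y))$, in total degree $i+u+b-2$. Here $MN'$ runs through the stabilizers in $\Gamma_m$ of the standard flags with $b\ge2$ blocks. Let $\nu'$ be the real dimension of $N'$. We treat the terms of $W_I$ separately, which accounts for a shift of at most $|I|$.

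(a) Suppose $u\le\nu'-d$. The coefficients are graded by lattices away from $\fl$, so Shapiro's lemma reduces us to $\fl$-arithmetic subgroups of $M$. These act properly on the product of a symmetric space of dimension $d_m-\nu'-b+1$ and an extended building of dimension $m$. The total degree is thus at most $d_m-1-d+m<d_m-1$.

(b) Suppose $u>\nu'-d$. Applying (\ref{nil}) to the central series of $N'$ filters $H_u(N',Y)$ by subquotients of $Y_{N'}\otimes\bigwedge^u{\rm gr}\,N'$. In every wedge of $u$ root vectors, all the root vectors of some embedding $\sigma$ occur.

Let $g_1,g_b\in M$ be multiplication by $\ell$ on the first and on the last block. They are central, so they act trivially on $H_i(M,\cdot)$. They also act trivially on the $N'$-coinvariants of the terms of $W_I$. If one of them acts on $Y_{N'}\otimes\bigwedge^u{\rm gr}\,N'$ through a fixed matrix without eigenvalue $1$, the homology is killed by a fixed integer, and so vanishes.

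The element $g_1$ has no eigenvalue $1$ on $\bigwedge^u{\rm gr}\,N'$. This proves 1. Let $V'$ be the largest proper subspace in the flag. The same argument disposes of the functions in $\cD_\fl$ supported outside $V'_\fl$, and of $\cD_\fl/\cD'_\fl$ when $V'=L$. Indeed, in both cases the coinvariants are measures on $(V/V')_\fl$, and these are fixed by $g_1$.

There remain the functions on $V'_\fl$. On them $g_b$ acts by $\cN(\ell)^t$, where $t=\dim V/V'$. Every eigenvalue of $g_b$ on $\bigwedge^u{\rm gr}\,N'$ contains some $\sigma(\ell)$ with exponent $-t\dim V'$. By multiplicative independence the product is not $1$ unless $\dim V'=1$. So the cone of the map in 2.\ has no homology in degree $j$.
\end{proof}

By 1., the image of $[X_m]_I$ under $\cL_\fl\to R$ lifts to a unique class
$$z_I^m\in H_{d_m+|I|}(W_I)\,.$$
For $m=1$ there is no boundary, and we put
$$\theta_I=\pair{[X_1]_I,\ \Eis\circ(\cN^{-n}\otimes\kappa'_I\otimes\kappa^0_\fl)}\,.$$

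Let $a$ be an integral cohomology class of $B\GL(F)^+$, of degree $d_n-(2n-1)d=d_{n-1}-\nu$. It gives a class on each $\Gamma_m$. By Quillen's additivity theorem, its restriction to $P^+$ is inflated from $\Gamma_1\times\Gamma_{n-1}$.

\begin{prop}\label{stokes}
For every $I\subset Q$,
$$2^d(1-\cN\fl^{1-n})\,\pair{z_I^n,\,a\,\gamma\,x_I}=\sum_{I'\subset I}\pm\,\theta_{I'}\,\pair{z^{n-1}_{I\smallsetminus I'},\,a\,e\,x_{I\smallsetminus I'}}\,.$$
\end{prop}

\begin{proof}
Put $t=d_n+|I|$. By Lemma \ref{bdry}, the boundary of $\kappa_\fl[X_n]_I$ comes from a class $\eta\in H_{t-1}(P,W_I\otimes\cD'_\fl)$. So $\kappa_\fl[X_n]_I$ is represented by a chain whose boundary represents $\eta$. Applying $\int:\cD_\fl\to R$ to this chain gives a cycle, which must represent $z_I^n$. In other words, the connecting map of $0\to\cD_\fl^0\to\cD_\fl\to R\to0$ takes $z_I^n$ to the image of $\eta$. Parts 1.\ and 2.\ of Lemma \ref{eis} now give
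$$\pair{z_I^n,a\,\gamma\,x_I}=\pm\pair{\eta,\,a\cup\Eis(\beta\otimes\kappa_I)}=\pm2^{-d}\pair{\eta^+,\,a\,e\cup\Eis(\res(\beta\otimes\kappa_I))}\,,$$
where $\eta^+$ is the transfer of $\eta$ to $P^+$.

Restrict the functions at $\fl$ to $L_\fl$. On $H_u(N,\cdot)$ with these coefficients, the element $g_b$ of the previous proof has eigenvalues $\prod_\sigma\sigma(\ell)^{n-1-u_\sigma}$ with $\sum u_\sigma=u$. So only $u=\nu$ contributes, both in absolute homology and relative to $\partial\bar X_{n-1}$. Thus $\eta^+$ becomes a class
$$\eta_1\in H_{t-1-\nu}(\Gamma_1\times\Gamma_{n-1},JW_I\otimes\cE_\fl^0)\,,$$
and in the last pairing $\beta$ is replaced by $\pm\cN^{-n}$.

To identify $\eta_1$ we apply two injective maps. First we replace $\cE^0_\fl$ by $\cE_\fl$; this is harmless since $g_1$ acts on the quotient by $\cN\fl^{n-1}$. Then we pass to homology relative to $\partial\bar X_{n-1}$. This is injective by Lemmas \ref{jac} and \ref{bdry}, because $H_j(\Gamma_1,W^1_{I'}\otimes\cE_\fl\otimes Y)=0$ for $j>d_1+|I'|+1$ and every $R$-module $Y$.

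The face $N(\R)\times X_1\times X_{n-1}$ occurs in the boundary of $[X_n]_I$ with its own fundamental class. By Lemma \ref{jac}, the image of $\eta_1$ is therefore that of $\sum_{I'}\pm\kappa'_\fl[X_1]_{I'}\times[X_{n-1}]_{I\smallsetminus I'}$. The operator $\fa\mapsto\fl\fa$ fixes $[X_1]_{I'}$, so
$$(1-\cN\fl^{1-n})\,\eta_1=\sum_{I'\subset I}\pm\,\kappa^0_\fl[X_1]_{I'}\times z^{n-1}_{I\smallsetminus I'}\,.$$
The last assertion of Lemma \ref{jac} finishes the proof.
\end{proof}

The following lemma adapts the argument of [DS].

\begin{lem}\label{ds}
There are $b_I\in R$ such that $\Theta=(\pm\theta_Q+\sum_{I\ne Q}b_I\theta_I)\prod_{\fq\in Q}X_\fq$.
\end{lem}

\begin{proof}
For $m=1$ we have $W_\fq\simeq R$. So we may view $\dot\kappa_\fq$ and the composite $o_\fq:W_\fq\to\cL_\fq[1]\to\cD_\fq[1]$ as smooth classes in $H^1(F_\fq^\times,\cD_\fq)$. Evaluation at $0$ maps this group injectively to ${\rm Hom}(F_\fq^\times,R)$, because the $H^1$ of the functions supported on $F_\fq^\times$ is generated by the coboundary of $1_{\fo_\fq}$. It takes $o_\fq$ to $\pm{\rm ord}_\fq$, and $\dot\kappa_\fq$ to a homomorphism that is $\pm x_\fq$ on units. Replacing $\dot\kappa_\fq$ by $o_\fq$ for all $\fq\notin I$ turns $\theta_Q$ into $\pm\theta_I$.

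Twist each $\cE_v\otimes\Omega$ by the local component of $\Psi^{-1}$. The product of these twists is trivial on $\Gamma_1$. Map $\cL_v$ to the twisted module by $\fo_v\mapsto1_{\fo_v}$ for $v\notin Q\cup\{\fl\}$, by $\kappa_\fl^0$ at $\fl$, and by $\fo_\fq\mapsto\Psi^{-1}1_{\fo_\fq^\times}$ at $\fq\in Q$. By 3.\ of Lemma \ref{eis}, and since $n$ is odd, $\Eis\circ(\cN^{-n}\otimes\cdot)$ takes the value $\pm\Theta$ on the image of $[X_1]_\emptyset$.

Now $\pm[X_1]_\emptyset$ is the image of $[X_1]_Q$ under the maps $W_\fq\to\cL_\fq[1]$. The resulting class at $\fq$ is the cocycle that is zero on units and equals $\pm\Psi^{-1}1_{\fo_\fq^\times}$ at $\varpi^{-1}$. Subtracting the coboundary of $\pm1_{\fo_\fq}$ gives a cocycle with values in $\cI$, whose evaluation at $0$ is $\pm(\Psi^{-1}-1)$. Modulo $\cI^2$ its class is therefore $\pm X_\fq\dot\kappa_\fq$ plus an $\cI$-multiple of $o_\fq$. Multiply these $\delta$ classes.
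\end{proof}

\section{\sc Regulators}

A group $\Gamma$ acting on $F_v^n$ has an \'etale Chern class $c_n\in H^{2n}(\Gamma\times{\rm Spec}\,F_v,R(n))$. For $\alpha\in H^1(F_v,R(1-n))$, local duality gives a map $\RG(F_v,R(n))\to R[-1]$, which turns $c_n$ into a class
$$\xi_v(\alpha)\in H^{2n-1}(\Gamma,R)\,.$$
The same definition works over $\Z_p$. Put $\xi_p=\sum_{\fp|p}\xi_\fp$. For $\fq\in Q$ let $\rho_\fq$ be the value of $\xi_\fq$ on the unramified class with $\Fr_\fq\mapsto1$. Up to sign, $\rho_\fq$ is the residue of $c_n$.

We now fix the class $a$. The Hurewicz map of a connective spectrum has kernel and cokernel of finite exponent in each degree. So a multiple of any homomorphism $K_i(F)\to\Z$ comes from a primitive integral class of $B\GL(F)^+$. Choose $d-1$ such classes of degree $1$ that are independent on $\fo^\times$. For each odd $k$ with $3\le k\le n-2$ choose $d$ independent ones of degree $2k-1$. Let $a$ be the product of all of these.

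Lemma \ref{bdry} also holds with rational coefficients when $I=\emptyset$. So $z^m_\emptyset$ is a rational class independent of $r$, carried by finitely many groups of automorphisms of projective $\fo[1/\ell]$-modules. Put $\chi=\pair{z_\emptyset^{n-1},a\,e}\in\Q$.

\begin{lem}\label{borel}
We have $\chi\ne0$. Let $\xi_1,\dots,\xi_d$ be classes of the form $\xi_v(\alpha)$, or sums of such, and let $\phi_1,\dots,\phi_d$ be the corresponding linear forms on $H^1(\fo[1/p],\Z_p(n))$. Then
$$\pair{z^n_\emptyset,\,a\,\xi_1\cdots\xi_d}\sim\chi\,A(F)\,(\phi_1\wedge\dots\wedge\phi_d)(\mathbf y)\,.$$
\end{lem}

\begin{proof}
The rational homology of $\GL(\fo[1/\ell])$ is the free graded commutative algebra on the $K$-groups. Let $\mathbf z$ be the component of $z^n_\emptyset\cap a$ in $\bigwedge^dK_{2n-1}(\fo)\otimes\Q$. A multiple of $z^n_\emptyset\cap a$ is represented by products of spheres. As $H^0(\fo[1/p\ell],\Z_p(k))=0$ for $k>0$, the Whitney formula shows that the part of $c_n$ of Galois degree $1$ is additive on such a product. So the left side equals $(\phi_1\wedge\dots\wedge\phi_d)(c_n\mathbf z)$, and it remains to find the Borel regulator of $\mathbf z$.

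The class ${\rm ord}_\fl\circ\det$ vanishes on stabilizers of lattices at $\fl$. By Lemma \ref{bdry} its cap product with $z^m_\emptyset$ is therefore zero. So, when pairing with $z^m_\emptyset$, we may replace $a$ by $t\,a_\infty$, with $t\in\R^\times$ independent of $m$. Here $a_\infty$ is the product of the Borel classes in the weights $k$ above and of $d-1$ of the classes $\log|\sigma\det|-\frac1d\log|\cN\det|$.

Let $b$ be the product of the $d$ Borel classes of weight $n$. The real cohomology of ${\rm SU}(n)/{\rm SO}(n)$ is exterior on generators of degrees $5,9,\dots,2n-1$. For ${\rm SU}(n-1)/{\rm SO}(n-1)$ the last generator is replaced by the Euler class. Hence $a_\infty b$ and $a_\infty e$ are represented by invariant volume forms on $X_n$ and $X_{n-1}$, which depend only on $n$ and $d$.

Such a form extends to $\bar X_m$, since in the corner coordinates $t_i$ it is a multiple of $\bigwedge t_i^{n_i}dt_i/t_i$ with integers $n_i>0$. Being of top degree, it defines a relative equivariant class. So its value on $z^m_\emptyset$ is the total volume of the arithmetic quotients that make up $[X_m]_\emptyset$. By Siegel's formula this volume is a constant times
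$$D_F^{m^2/2}\ {\rm Res}_{s=1}\zeta_F(s)\ \zeta_F(2)\cdots\zeta_F(m)\,.$$
Thus $\chi\neq0$, and $\pair{\mathbf z,b}/\chi$ is a constant times $D_F^{n-1/2}\zeta_F(n)$, hence a constant times $\zeta^*_F(1-n)$. The regulators of Borel and Beilinson agree up to a constant, so $c_n\mathbf z\sim\chi\,A(F)\,\mathbf y$.
\end{proof}

\begin{lem}\label{tame}
The classes $z_Q^n\cap x_Q\prod_{\fq\in Q}\rho_\fq$ and $z^n_\emptyset\cap\prod_{\fq\in Q}\xi_\fq(\psi_\fq)$ agree in $H_*(\Gamma_n,R)$ up to a unit.
\end{lem}

\begin{proof}
We first compute $\rho_\fq$ in the equivariant cohomology of $\cG_\fq$. To a vertex $(\Lambda,l)$ attach the affine space over $\fo_\fq$ of lines in $\Lambda$ that reduce to $l$. It carries a tautological line bundle $\mathcal S$ and a quotient bundle $\mathcal Q$. For an edge, a line that reduces to $l'$ in $\Lambda'$ reduces to $l$ in $\Lambda$. This gives a map of affine spaces, which in suitable coordinates is multiplication by $\varpi$. It identifies the bundles $\mathcal Q$, while the bundles $\mathcal S$ differ by the factor $\varpi$.

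By homotopy invariance we may compute $c_n$ on the simplicial scheme associated with this diagram. On its generic fibre $c_n=c_1(\mathcal S)\,c_{n-1}(\mathcal Q)$. The second factor extends over $\fo_\fq$. The residue of the first is, up to sign, the cocycle $o$ with value $1$ on every edge. Hence $\rho_\fq=\pm\,o\cup c'$, where $c'$ restricts at a vertex to the geometric Chern class $c_{n-1}((\Lambda/\varpi\Lambda)/l)$.

Cap product with $o$ is induced by the projection $W_\fq\to\cV[1]$. These projections take $z_Q^n$ to the image of $z_\emptyset^n$ under the maps $\Lambda\mapsto\sum_l(\Lambda,l)$, because both lift the fundamental class and Lemma \ref{bdry} applies. So we must show that the transfer of $x_\fq\cup c'$, from the stabilizer of a line to $\GL_n(k)$, is a unit times $\xi_\fq(\psi_\fq)$.

The index of the diagonal torus in $\GL_n(k)$ has the same $p$-part as $n!$, so we may restrict to this torus. Over $k$ its $i$-th coordinate has first Chern class $u_i+x_i\otimes f$. Here $u_i$ is the geometric class, $x_i$ is $x_\fq$ applied to that coordinate, and $f$ generates $H^1(k,R)$. Thus $\xi_\fq(\psi_\fq)$ is a unit times $\sum_ix_i\prod_{j\ne i}u_j$.

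In the double coset formula for the transfer, the coordinate lines contribute this same sum. Any other line has as stabilizer a proper direct factor of the torus. Restriction to such a factor is surjective and its index is $0$ in $R$, so the transfer from it vanishes.
\end{proof}

\begin{lem}\label{local}
In $H^*(\Gamma_n,\Z_p)\otimes\Q$ we have $\gamma\sim\mu^{-1}\,\xi_p(\alpha_1)\cdots\xi_p(\alpha_d)$.
\end{lem}

\begin{proof}
For a compact $p$-adic Lie group, let $\int$ denote evaluation on the fundamental class of a torsion free open pro-$p$ subgroup, divided by the index. We claim that, up to a fixed unit,
\begin{equation}\label{gysin}
\int_{G_n}\gamma\cup b=\int_{G_{n-1}}b\qquad\text{for all }b\in H^*_{\rm cont}(G_n,\Q_p)\,.
\end{equation}

Let $G^j=1+p^jM_n(\fo_p)$, let $P^j$ be the stabilizer of $e_1$ in it, and let $O=e_1+p^jV_p$ be the orbit. In the coordinate $w\mapsto e_1+p^jw$, an element $g$ acts on $O$ by $w\mapsto gw+(g-1)e_1/p^j$. This embeds $G^j$ in $G^j\ltimes V_p$. By the characterization of $h$, the class $h(1_O)\in H^{nd}(G^j,\mathbb F_p)$ is the pullback of $h(1)$.

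For large $j$, the class $h(1)$ on $G^j\ltimes V_p$ is the product of the coordinates of the projection to $V_p/p$, since this is true on the intersection $V_p$ of these groups. So $h(1_O)$ is a product of independent elements of $H^1(G^j,\mathbb F_p)$. It is non-zero, because the cohomology of $G^j$ is exterior by Lazard's theorem. By Poincar\'e duality, $y\mapsto\int_{G^j}h\cup y$ is then non-zero modulo $p$ on $H^{\dim P^j}(P^j,\Z_p(\varepsilon^{-1}))\simeq\Z_p$. So it is a unit times $\int_{P^j}$. Corestriction gives the same relation between $G_n$ and $G_{n-1}\ltimes N_p$, and the choice $y=\beta\cup b$ yields (\ref{gysin}).

Again by Lazard, $H^*_{\rm cont}(G_m,\Q_p)$ is exterior on the coordinates of the primitive classes $\lambda_k\in H_{\rm cont}^{2k-1}(G_m,F_p)$, $k\le m$. We normalize these as in [HK2]. Let $L_k$ be the product of the $d$ coordinates of $\lambda_k$ in a basis of $\fo_p$. Extending scalars to $\overline\Q_p$ shows that $L_1\cdots L_m\sim D_F^{m(m-1)/2}\,\omega$, where $\omega$ generates the top forms on the $\Z_p$-module $M_m(\fo_p)$.

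For uniform groups Lazard's isomorphism respects the integral structures [HKN]. So, up to units, $\int_{G^j}\omega=p^{jdm^2}$ and $\int_{G_m}\omega=\prod_{\fp|p}\prod_{k\le m}(1-\cN\fp^{-k})^{-1}$. As $\lambda_n$ vanishes on $G_{n-1}$, (\ref{gysin}) and Poincar\'e duality give
$$\gamma\sim D_F^{1-n}\prod_{\fp|p}(1-\cN\fp^{-n})\cdot L_n\,.$$

Let $\exp:F_p\to H^1(F_p,\Q_p(n))$ be the Bloch--Kato exponential. Conjecture $C_{EP}(\Q_p(n))$ of Fontaine and Perrin-Riou is proved in [FKM] for all finite extensions of $\Q_p$; the unramified case goes back to [BK, Theorem 4.2]. It says that
$$\Z_p\cdot\exp^{-1}(\mathbf y_p)=(n-1)!^{\,d}\,D_F^{n-1}\prod_{\fp|p}(1-\cN\fp^{-n})^{-1}\cdot\textstyle\bigwedge^d_{\Z_p}\fo_p\,.$$
Consequently $\gamma\sim\mu^{-1}\prod_i\pair{\alpha_i,\exp\lambda_n}$.

It remains to see that $\pair{\alpha,\exp\lambda_n}=\pm\xi_\fp(\alpha)$ for $\alpha\in H^1(F_\fp,\Q_p(1-n))$. By homological stability both sides lie in $H^{2n-1}(B\GL(\fo_\fp)^+,\Z_p)\otimes\Q$. Both are primitive: for $\xi_\fp$, the cross terms of the Whitney formula are torsion, because $\RG(F_\fp,\Q_p(k))$ starts in degree $1$ when $k>0$. The $p$-completion of $B\GL(\fo_\fp)^+$ is an $H$-space of finite type over $\Z_p$. So both classes are determined by their values on $K_{2n-1}(\fo_\fp;\Z_p)\otimes\Q\simeq H^1(F_\fp,\Q_p(n))$. The main theorem of [HK2] is that $c_n=\exp\circ\lambda_n$ on the uncompleted group $K_{2n-1}(\fo_\fp)$. By Lemma \ref{span} this suffices.
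\end{proof}

\section{\sc Proof of the main result}

We have to prove (\ref{goal}). Let $I\subset Q$ and $i\le\delta$. The stabilizer in $\Gamma_n$ of a lattice away from $I\cup\{\fl\}$ acts on a vector bundle over the complement of these primes in ${\rm Spec}\,\fo[1/p]$. By global reciprocity, the sum of the $\xi_v(\alpha_i)$ over $v\in I$ and $v|p\fl\infty$ vanishes on this stabilizer. The terms at $\fl$ and $\infty$ are negligible, as $H^1(F_v,\Z_p(1-n))$ is finite there. So, in pairings with $z_I^n$,
\begin{equation}\label{rec}
\xi_p(\alpha_i)=-\sum_{\fq\in I}\alpha_i(\Fr_\fq)\,\rho_\fq\qquad(i\le\delta)\,.
\end{equation}

Suppose first that $I\ne Q$. Then these $\delta$ classes of odd degree lie in the span of fewer than $\delta$ classes, so their product is zero. By Lemma \ref{local}, the left side of Proposition \ref{stokes} vanishes. On the right side $\theta_I$ has coefficient $\pm\chi\ne0$. Induction on $|I|$ gives
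$$\theta_I=0\qquad\text{for all }I\ne Q\,.$$

Now take $I=Q$. Lemma \ref{ds} and Proposition \ref{leading} show that $\theta_Q$ is a unit times $(1-\cN\fl^{1-n})\,\tau\,p^{2c}$. So Proposition \ref{stokes} reads
$$\pair{z_Q^n,\,a\,\gamma\,x_Q}\sim\chi\,\tau\,p^{2c}\,.$$
We compute the same number by means of \S4:
\begin{align*}
\pair{z_Q^n,\,a\,\gamma\,x_Q}
&\sim\mu^{-1}p^c\,\big\langle z_Q^n,\ a\,x_Q\textstyle\prod_{\fq}\rho_\fq\prod_{i>\delta}\xi_p(\alpha_i)\big\rangle
&&\text{by Lemmas \ref{local}, \ref{primes} and (\ref{rec})}\\
&\sim\mu^{-1}p^c\,\big\langle z_\emptyset^n,\ a\textstyle\prod_{\fq}\xi_\fq(\psi_\fq)\prod_{i>\delta}\xi_p(\alpha_i)\big\rangle
&&\text{by Lemma \ref{tame}}\\
&\sim\mu^{-1}p^c\,\chi\,A(F)\,\tau\mu\,\det(y_i(\Fr_{\fq_j}))_{i,j\le\delta}
&&\text{by Lemma \ref{borel} and (\ref{y})}\\
&\sim A(F)\,\chi\,\tau\,p^{2c}
&&\text{by Lemma \ref{primes}.}
\end{align*}
In the third line we used that $\psi_\fq$ pairs with an unramified class $y$ to a unit times $y(\Fr_\fq)$, and that $y_1,\dots,y_\delta$ vanish at $p$.

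The number $\chi\,\tau\,p^{2c}$ lies in $\Q_p^\times$ and does not depend on $r$, so it can be cancelled. Hence $A(F)\sim1$, and the theorem is proved.\qed

\section{\sc About complex places}

Let $K$ be a CM field with maximal real subfield $F$, and let $n$ still be odd. Then $\zeta_K/\zeta_F$ is critical at $1-n$, and the regulators of $K$ and $F$ agree up to a power of $2$. So the theorem and [Wi1] give Lichtenbaum's formula for $\zeta_K^*(1-n)$ up to a power of $2$.

Our argument does not cover CM fields at even $n$, nor general fields with complex places. It needs the units of the base field to have rank $d-1$, which is the degree of the Eisenstein class for $\GL_1$.

\section*{\sc References}
\small
\begin{itemize}\setlength{\itemsep}{0pt}
\item[{[BCG]}] Bergeron, N., Charollois, P., Garc\'ia, L., \emph{Transgressions of the Euler class and Eisenstein cohomology of $\GL_N(\Z)$.} Jpn.~J.~Math. {\bf 15} (2020), 311--379
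\item[{[BG]}] Burns, D., Greither, C., \emph{On the equivariant Tamagawa number conjecture for Tate motives.} Invent.~Math. {\bf 153} (2003), 303--359
\item[{[BK]}] Bloch, S., Kato, K., \emph{$L$-functions and Tamagawa numbers of motives.} The Grothendieck Festschrift I, Birkh\"auser (1990), 333--400
\item[{[BKL]}] Beilinson, A., Kings, G., Levin, A., \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields.} Math.~Ann. {\bf 371} (2018), 1449--1495
\item[{[Bo]}] Borel, A., \emph{Cohomologie de ${\rm SL}_n$ et valeurs de fonctions z\^eta aux points entiers.} Ann.~Scuola Norm.~Sup.~Pisa (4) {\bf 4} (1977), 613--636
\item[{[BS]}] Borel, A., Serre, J.-P., \emph{Corners and arithmetic groups.} Comment.~Math.~Helv. {\bf 48} (1973), 436--491
\item[{[BY]}] Borel, A., Yang, J., \emph{The rank conjecture for number fields.} Math.~Res.~Lett. {\bf 1} (1994), 689--699
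\item[{[Ch]}] Chen, X., \emph{Special values of zeta functions, higher Fitting ideals and the Birch--Tate formula for tori.} arXiv:2612.06070
\item[{[Co]}] Colmez, P., \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques.} Invent.~Math. {\bf 91} (1988), 371--389
\item[{[DKS]}] Dasgupta, S., Kakde, M., Silliman, J., \emph{On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field.} arXiv:2312.09849
\item[{[DR]}] Deligne, P., Ribet, K., \emph{Values of abelian $L$-functions at negative integers over totally real fields.} Invent.~Math. {\bf 59} (1980), 227--286
\item[{[DS]}] Dasgupta, S., Spie{\ss}, M., \emph{Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units.} J.~Eur.~Math.~Soc. {\bf 20} (2018), 2643--2683
\item[{[FKM]}] Flach, M., Krause, A., Morin, B., \emph{The de Rham and the syntomic logarithm.} Preprint
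\item[{[Fl]}] Flach, M., \emph{On the cyclotomic main conjecture for the prime 2.} J.~reine angew.~Math. {\bf 661} (2011), 1--36
\item[{[FM]}] Flach, M., Morin, B., \emph{Weil-\'etale cohomology and zeta-values of proper regular arithmetic schemes.} Doc.~Math. {\bf 23} (2018), 1425--1560
\item[{[HK1]}] Huber, A., Kings, G., \emph{Bloch--Kato conjecture and main conjecture of Iwasawa theory for Dirichlet characters.} Duke Math.~J. {\bf 119} (2003), 393--464
\item[{[HK2]}] Huber, A., Kings, G., \emph{A $p$-adic analogue of the Borel regulator and the Bloch--Kato exponential map.} J.~Inst.~Math.~Jussieu {\bf 10} (2011), 149--190
\item[{[HKN]}] Huber, A., Kings, G., Naumann, N., \emph{Some complements to the Lazard isomorphism.} Compos.~Math. {\bf 147} (2011), 235--262
\item[{[Li]}] Lichtenbaum, S., \emph{Values of zeta-functions, \'etale cohomology, and algebraic $K$-theory.} Lecture Notes in Math. {\bf 342} (1973), 489--501
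\item[{[RW]}] Ritter, J., Weiss, A., \emph{Congruences between abelian pseudomeasures.} Math.~Res.~Lett. {\bf 15} (2008), 715--725
\item[{[Sc]}] Schneider, P., \emph{\"Uber gewisse Galoiscohomologiegruppen.} Math.~Z. {\bf 168} (1979), 181--205
\item[{[We]}] Weibel, C., \emph{The $K$-book.} Grad.~Stud.~Math. {\bf 145}, AMS (2013)
\item[{[Wi1]}] Wiles, A., \emph{The Iwasawa conjecture for totally real fields.} Ann.~of Math. {\bf 131} (1990), 493--540
\item[{[Wi2]}] Wiles, A., \emph{On a conjecture of Brumer.} Ann.~of Math. {\bf 131} (1990), 555--565
\end{itemize}

\end{document}
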